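\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{dfn}[thrm]{Definition}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{conv}[thrm]{Convention}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\G}{\boldsymbol G}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\Po}{\mathcal P}
\newcommand{\E}{\mathbb E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{abstract}
All positive solutions of the Yamabe equation on the punctured quaternionic and octonionic Heisenberg groups are determined, with no assumption of symmetry, growth or finite energy. Apart from the standard bubbles they form, up to dilation, one family of Fowler type solutions parametrized by the Pohozaev invariant. This family describes every non-removable isolated singularity, and all solutions of the quaternionic contact Yamabe problem on Hopf manifolds.
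\end{abstract}

\title[Isolated singularities of the Yamabe equation]{Isolated singularities of the Yamabe equation on the quaternionic and octonionic Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The boundary of the quaternionic hyperbolic space is the sphere $S^{4n+3}$ with its standard quaternionic contact (qc) structure in the sense of Biquard \cite{Biq}. This is a distribution of codimension three, the kernel of an $\R^3$-valued one-form which is determined up to a rotation and a positive factor. Each choice of the factor has a qc-scalar curvature, and the qc Yamabe equation says that this curvature is constant. Ivanov, Minchev and Vassilev found all of its solutions on the sphere, first in dimension seven \cite{IMV1} and later in all dimensions \cite{IMV2}. Their result corresponds to the theorems of Obata in the Riemannian case and of Jerison and Lee \cite{JL} in the CR case.

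In the Riemannian case Caffarelli, Gidas and Spruck \cite{CGS} went much further. They classified the solutions on the sphere with one or two points removed, and showed that these model all isolated singularities; see also \cite{KMPS}. Their proof uses reflections in spheres to reduce the problem to Fowler's ordinary differential equation. On the boundaries of the other rank one symmetric spaces there are no such reflections, and even the most symmetric solutions depend on two variables. The CR case was settled only very recently, by Liao and Zhou \cite{LZ} and by Xu and Yang \cite{XY1,XY2}. Here we treat the two remaining geometries, the quaternionic and the octonionic one.

\begin{thrm}\label{t:sphere}
Let $\eta$ be a contact form on $S^{4n+3}$ minus two points, $n\ge1$, which is conformal to the standard form and has constant positive qc-scalar curvature. Up to a constant factor and a conformal qc automorphism, $\eta$ is either the standard form or one of the Fowler forms, the one-parameter family given by Theorem \ref{t:global} b).
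\end{thrm}

We prove this on the group. Let $\G=\R^k\times\R^m$ be a quaternionic Heisenberg group, $(k,m)=(4n,3)$, or the octonionic Heisenberg group, $(k,m)=(8,7)$. Let $J_1,\dots,J_m$ be the left multiplications by the imaginary units on $\R^k=\mathbb H^n$ or $\mathbb O$. The sub-Laplacian is
\[
\triangle_{\G}=\sum_{i=1}^kX_i^2,\qquad X_i=\partial_{x_i}+\tfrac12\sum_{\alpha=1}^m(J_\alpha x)_i\,\partial_{t_\alpha}.
\]
We denote the identity by $o$, the dilations by $D_\lambda(x,t)=(\lambda x,\lambda^2t)$, and the gauge by $\rho=(|x|^4/16+|t|^2)^{1/4}$. With $Q=k+2m$, the Yamabe equation is
\begin{equation}\label{e:Y}
-\triangle_{\G}u=k\gamma\,u^p,\qquad \gamma=\frac{Q-2}4,\qquad p=\frac{Q+2}{Q-2}=1+\frac1\gamma .
\end{equation}
It is invariant under left translations and under $u\mapsto u_\lambda=\lambda^{2\gamma}u\circ D_\lambda$. We call compositions of these maps \emph{rescalings}. The \emph{bubbles} are the rescalings of the solution
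\[
B=\big[(1+|x|^2/4)^2+|t|^2\big]^{-\gamma}.
\]
Let $\mathcal Z$ be the generator of the dilations. For a solution $u$ the vector field
\[
(\mathcal Zu+2\gamma u)\sum_i(X_iu)X_i-\Big(\frac12\sum_i(X_iu)^2-\frac{k\gamma}{p+1}u^{p+1}\Big)\mathcal Z
\]
is divergence free. Its outward flux $\Po(u)$ through $\{\rho=r\}$ is the \emph{Pohozaev invariant}. It does not depend on $r$, and $\Po(u_\lambda)=\Po(u)$.

\begin{thrm}\label{t:global}
There is a number $\Po_*<0$ such that every positive solution of \eqref{e:Y} on $\G\setminus\{o\}$ has $\Po(u)\in[\Po_*,0]$. Moreover:
\begin{enumerate}[a)]
\item $\Po(u)=0$ if and only if $u$ is a bubble. In particular, every positive entire solution is a bubble.
\item For each $\Po\in[\Po_*,0)$ there is, up to dilation, exactly one solution $u^{\Po}$ with this invariant, the \emph{Fowler solution}. It depends only on $|x|$ and $|t|$, and $\rho^{2\gamma}u^{\Po}$ lies between two positive constants.
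\item For $\Po=\Po_*$ the function $\rho^{2\gamma}u^{\Po}$ is invariant under all dilations. For $\Po_*<\Po<0$ it is periodic and non-constant in $\log\rho$.
\end{enumerate}
\end{thrm}

The next result describes the local behavior of singular solutions.

\begin{thrm}\label{t:local}
Let $u$ be a positive solution of \eqref{e:Y} in a punctured neighborhood of $o$. Either $\Po(u)=0$ and $u$ extends smoothly across $o$, or $\Po=\Po(u)\in[\Po_*,0)$ and
\[
\lim_{r\to0}\ \inf_{\lambda>0}\ \sup_{r\le\rho\le2r}\Big|\frac{u}{(u^{\Po})_\lambda}-1\Big|=0 .
\]
\end{thrm}

Theorem \ref{t:global} also determines the solutions of the qc Yamabe problem on a family of compact manifolds where uniqueness fails. Schoen's analysis of $S^1\times S^{n-1}$ \cite{S} is the Riemannian model.

\begin{cor}\label{c:Hopf}
Let $\G$ be quaternionic. Let $M$ be the quotient of $\G\setminus\{o\}$ by the group generated by $D_\lambda\circ R$, where $\lambda>1$ and $R$ is an automorphism acting orthogonally on $x$ and on $t$. Up to constant factors, the forms of constant qc-scalar curvature in the conformal class of $M$ are given exactly by the Fowler solutions with $u_\lambda=u$. There is only one if $\log\lambda<\pi\sqrt{2/(3n+9)}$. Their number modulo dilations tends to infinity with $\lambda$.
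\end{cor}

For entire solutions of finite energy, Theorem \ref{t:global} a) was conjectured by Garofalo and Vassilev \cite{GV}. It is proved in \cite{IMV1,IMV2} in the quaternionic case and by Lin \cite{Lin} in the octonionic case. Li and Shi \cite{LS} removed the energy assumption for entire solutions on the quaternionic groups. We use none of these results. Singular solutions in the CR case were first constructed by Afeltra \cite{Af1,Af2}.

The plan of the proof comes from the CR case. Both \cite{LZ} and \cite{XY2} extend a solution to the complex ball by an iteration which preserves plurisubharmonicity of the logarithm. We follow \cite{LZ} in inverting the operator on polynomials, and \cite{XY2} in showing that transverse derivatives decay along the iteration. The barycenter argument of Lemma \ref{l:iso} is adapted from J.~Li \cite{Li}. The idea of determining a symmetric solution by two scalar Cauchy data, and of varying the Hamiltonian, is also in \cite{LZ,XY2}, where it is traced to work of Jin, Liao and Xiong and of Wei and Yang.

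There are two main additions. First, holomorphic functions are not available, and over the octonions there are no homogeneous coordinates. We replace them by a commuting family of second order operators attached to quaternionic and octonionic lines, Lemma \ref{l:ops}. Second, the symmetric solutions are classified by means of a monotonicity formula, Theorem \ref{t:mono}. Its positivity rests on pointwise bounds which are sharp on the bubbles, and on spectral inequalities which depend on the dimension of the center.

\begin{rmrk}
Theorem \ref{t:local} gives convergence to one orbit of the dilation group. We do not prove a rate of convergence or convergence of the phase, both of which are known in the CR case \cite{LZ,XY2}.
\end{rmrk}

\textbf{Organization of the paper.} Section \ref{s:ball} describes the ball model and its operators. In Section \ref{s:ext} we extend solutions to the ball. Section \ref{s:sym} contains the growth estimates and the symmetry, and Section \ref{s:mono} the monotonicity formula. The main theorems are proved in the last section.

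\begin{conv}
Throughout the paper:
\begin{itemize}
\item A solution is positive and smooth on its domain.
\item $J_0=\mathrm{Id}$. For $w=(w_0,t)\in\R^{m+1}$ we write $\bar w=(w_0,-t)$, $wx=\sum_{\alpha=0}^mw_\alpha J_\alpha x$, and $1=(1,0)$.
\item On $\G$ we put $w=(|x|^2/4,t)$, so that $|w|=\rho^2$ and $B=|1+w|^{-2\gamma}$.
\item $\B$ and $S$ are the unit ball and sphere of $\R^k\times\R^{m+1}$. The measure on $S$ has total mass one.
\end{itemize}
\end{conv}

\section{The Heisenberg groups and the unit ball}\label{s:ball}

We use freely the standard theory of $\triangle_{\G}$ \cite{F,BLU,CGL}: interior regularity, the Folland--Stein inequality, Harnack's inequality with a bounded potential, and Kaplan's fundamental solution, which is a multiple of $|w|^{-2\gamma}$. By the theorems of B\^ocher and Liouville, a positive harmonic function on $\G\setminus\{o\}$ is a combination of $|w|^{-2\gamma}$ and $1$.

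\begin{lemma}\label{l:weak}
A solution $u$ in a punctured neighborhood of $o$ is in $L^p$ near $o$, satisfies \eqref{e:Y} across $o$ in the sense of distributions, and has $\liminf_{o}u>0$.
\end{lemma}

\begin{proof}
Testing with a high power of an annular cut-off and using Young's inequality gives $\int_{r<\rho<2r}u^p\le Cr^{2\gamma}$. Hence $u\in L^p$ and $r^{-2}\int_{\rho<r}u\le Cr^{2\gamma}$, so a cut-off at $o$ can be removed. The last claim is the minimum principle for positive superharmonic functions.
\end{proof}

\subsection{Lines and their operators}
By a \emph{line} in $\R^k\times\R^{m+1}=\mathbb H^{n+1}$ or $\mathbb O^2$ we mean a quaternionic or octonionic line through $0$. These are the subspaces $\{(w\eta,w):w\in\R^{m+1}\}$, $\eta\in\R^k$, and their limits. Each $Z\ne0$ lies in one line $\Lambda_Z$. The orthogonal complement of a line is an orthogonal sum of lines. The orthogonal projection $\Pi_\Lambda$ onto a line multiplies all lengths in any other line $\Lambda'$ by the same factor $\cos(\Lambda,\Lambda')$. We write $\nabla_\Lambda=\Pi_\Lambda\nabla$, and $\Delta_\Lambda$ for the trace of the Euclidean Hessian over $\Lambda$.

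For $a\in\{\gamma,\gamma+1\}$ let $c_a=2a+1-m$, so that $c_\gamma=k/2$ and $c_{\gamma+1}=k/2+2$. For any point $Z'$ of $\R^k\times\R^{m+1}$ define
\[
H^a_{Z'}=|Z-Z'|^2\Delta_{\Lambda_{Z-Z'}}+2c_a(Z-Z')\cdot\nabla+2ac_a,\qquad L_a=\Delta-H_0^a .
\]
Since $|Z|^2|\Pi_{\Lambda_Z}\zeta|^2=|\zeta|^2|\Pi_{\Lambda_\zeta}Z|^2$ is quadratic in $Z$, these operators preserve polynomials and do not raise the degree. A \emph{kernel} is a positive multiple of a function $|\Pi_\Lambda Z-\tau|^2$ with $\tau\in\Lambda$.

\begin{lemma}\label{l:ops}
\begin{enumerate}[i)]
\item Let $\kappa=|\Pi_\Lambda Z-\tau|^2$. The operators $\Delta_{\Lambda'}$, $H^a_{Z'}$ and $L_a$ send $\kappa^{-a}$ to $2ac_a\ell\,\kappa^{-a-1}$, where $\ell$ is $\cos^2(\Lambda,\Lambda')$, $\kappa(Z')$ and $1-|\tau|^2$, respectively.
\item A differential operator which annihilates $\kappa^{-a}$ off $\{\kappa=0\}$ for a dense set of kernels is zero.
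\item $L_{\gamma+1}H^\gamma_{Z'}=H^{\gamma+1}_{Z'}L_\gamma$ and $L_{\gamma+1}\Delta_\Lambda=\Delta_\Lambda L_\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $g=\Pi_\Lambda Z-\tau$ and $y=\Pi_\Lambda(Z-Z')$. On $\Lambda$ we have $\Delta|g|^{-2a}=2ac_a|g|^{-2a-2}$. Since $\Pi_\Lambda$ is conformal on every line,
\[
H^a_{Z'}|g|^{-2a}=2ac_a\big(|y|^2-2y\cdot g+|g|^2\big)|g|^{-2a-2},\qquad |g-y|^2=\kappa(Z').
\]
The other two formulas in i) follow in the same way.

For ii) freeze the coefficients at a point, and let $\pi$ be the restriction of the full symbol to $\Lambda$. Varying $\tau$ we get $\pi(\partial)|g|^{-2a}=0$ for all $g\neq0$. If $h$ is a harmonic polynomial of degree $d$, Hobson's formula shows that $h(\partial)\Delta^j|g|^{-2a}$ is a multiple of $h(g)|g|^{-2a-2j-2d}$. The multiple is non-zero because $2a>m-1$. Hence $\pi=0$, and the lines cover the whole space.

By i) both sides of each identity in iii) agree on all $\kappa^{-\gamma}$, so iii) follows from ii).
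\end{proof}

The operator $L_a$ is elliptic in $\B$. On $S$ it equals
\begin{equation}\label{e:bdry}
L_a=\triangle_S+(k-2c_a)Z\cdot\nabla-2ac_a,
\end{equation}
where $\triangle_S$ is the horizontal Laplacian of the Hopf fibration. Thus $-L_\gamma$ restricts to the conformal sub-Laplacian $\A=-\triangle_S+k\gamma$. On spherical harmonics of degree $l$,
\[
-\triangle_S\ge l(l+k+m-1)-l(l+m-1)=lk,
\]
with equality for $l=0,1$. Hence the kernel of $\A-pk\gamma=-\triangle_S-k$ consists of the linear functions.

For $\zeta\in S$ let $\kappa(Z,\zeta)=|\Pi_{\Lambda_\zeta}Z-\zeta|^2$, and let $\delta=1-|Z|^2$. As a function of $\zeta$, $\kappa(Z,\zeta)=|Z|^2\,|\Pi_{\Lambda_Z}\zeta-Z/|Z|^2|^2$ is again a kernel. Therefore
\begin{equation}\label{e:Poisson}
\A_\zeta\,\kappa(Z,\zeta)^{-\gamma}=k\gamma\,\delta(Z)\,\kappa(Z,\zeta)^{-\gamma-1},\qquad Z\in\B .
\end{equation}
The right side concentrates at a point as $Z$ tends to $S$. So, for a suitable $c_0>0$, the potential $\mathcal Kf(Z)=c_0\int_S\kappa(Z,\cdot)^{-\gamma}f$ satisfies $L_\gamma\mathcal Kf=0$ in $\B$ and $\mathcal Kf|_S=k\gamma\A^{-1}f$. It is continuous on $\overline\B$ for bounded $f$, and $\A^{-1}$ is compact on $L^1(S)$.

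\subsection{The Cayley transform}
The Siegel domain is $\{(x,w):s>0\}$, where $s=w_0-|x|^2/4$. Its boundary is $\G$. On it we consider
\[
\tilde L_a=\Delta_x+\sum_{\alpha=0}^mJ_\alpha x\cdot\nabla_x\partial_{w_\alpha}+w_0\Delta_w+c_a\partial_{w_0}.
\]
In the coordinates $(x,t,s)$ this is $\triangle_{\G}+s\Delta_w+2(a-\gamma)\partial_s$. With $\jmath=|1+w|^2$, the Cayley transform
\[
\mathcal C(x,w)=\big(\jmath^{-1}(1+\bar w)x,\ 2\jmath^{-1}(1+\bar w)-1\big)
\]
satisfies $\delta\circ\mathcal C=4s/\jmath$. It maps the Siegel domain onto $\B$, and $\G$ onto $S\setminus\{P\}$, where $P=(0,-1)$. We claim that
\begin{equation}\label{e:Cayley}
\begin{aligned}
\tilde L_a(\jmath^{-a}F\circ\mathcal C)&=\jmath^{-a-1}(L_aF)\circ\mathcal C,\\
\Delta_w(\jmath^{-a}F\circ\mathcal C)&=\jmath^{-a-1}(H^a_PF)\circ\mathcal C .
\end{aligned}
\end{equation}
Define $\beta(\eta,x)\in\R^{m+1}$ by $\beta(\eta,x)\cdot w=w\eta\cdot x$. In our groups $|\beta(w\eta,x)|=|\beta(\eta,wx)|=|w||\beta(\eta,x)|$, which is the $J^2$ condition of \cite{CDKR}. The multiples of the functions $\kappa_{\eta,\tau}=|w-\beta(\eta,x)-\tau|^2$ are dense among the kernels. The operators $L_a$, $H_P^a$, $\tilde L_a$ and $\Delta_w$ act on $\kappa_{\eta,\tau}^{-a}$ as in Lemma \ref{l:ops} i), with $\ell$ equal to
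\[
1+|\eta|^2-|\tau|^2,\qquad |1+\tau|^2,\qquad \tau_0+|\eta|^2,\qquad 1,
\]
respectively. Expanding the squares gives $\jmath\,\kappa_{\eta,\tau}\circ\mathcal C=|1+\tau|^2\kappa_{\eta',\tau'}$, where
\[
\eta'=-\frac{(1+\tau)\eta}{|1+\tau|^2},\qquad\tau'=\frac{2(1+\bar\tau)}{|1+\tau|^2}-1 .
\]
Since $|1+\tau|^2(\tau_0'+|\eta'|^2)=1+|\eta|^2-|\tau|^2$, Lemma \ref{l:ops} ii) proves \eqref{e:Cayley}.

From now on we identify the two models. A solution $u$ corresponds to the function $v=u/B$ on $S$, which solves
\begin{equation}\label{e:YS}
\A v=k\gamma v^p .
\end{equation}
The measure on $S$ is a multiple of $B^{p+1}dx\,dt$. The map $Z\mapsto-Z$ preserves \eqref{e:YS} and exchanges $o$ with $P$; it is the Kelvin transform.

Finally, let $\D=-(s^2\Delta_w+s\triangle_{\G}-2\gamma s\partial_s)-\gamma(\gamma+1)$. This is a shifted Laplace--Beltrami operator of the hyperbolic space. It commutes with the left translations and the dilations, which together act transitively. For $a=\gamma,\gamma+1$ we have $\D(s^a\tilde F)=-s^{a+1}\tilde L_a\tilde F$, that is,
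\begin{equation}\label{e:D}
\D(\delta^aF)=-\tfrac14\delta^{a+1}L_aF .
\end{equation}
The hyperbolic length of a differential is therefore given by
\[
\|df\|^2=\tfrac14\delta\,\Gamma(f),\qquad\Gamma(f)=|\nabla f|^2-|Z|^2|\nabla_{\Lambda_Z}f|^2 .
\]

\section{Extension to the ball}\label{s:ext}

For a positive function $F$ put $M^a_\Lambda F=\Delta_\Lambda F-\frac{c_a}{2a}|\nabla_\Lambda F|^2/F$. With $y=Z-Z'$ and $\Lambda=\Lambda_y$,
\begin{equation}\label{e:square}
H^a_{Z'}F=|y|^2M^a_\Lambda F+\frac{c_a}{2aF}\Big||y|\nabla_\Lambda F+2aF\frac y{|y|}\Big|^2 .
\end{equation}

\begin{dfn}
A smooth positive function $F$ on $\B$ is \emph{$a$-admissible} if $H^a_{Z'}F\ge0$ for all $Z'$. By \eqref{e:square} this holds exactly when $M_\Lambda^aF\ge0$ for all lines $\Lambda$. We write $F\in\mathcal F_a$ if, in addition, $F$ is positive and continuous on $\overline\B$ and $\Delta F$ is bounded.
\end{dfn}

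Admissibility means that $F^{(m-1)/2a}$ is plurisubharmonic in the sense of Alesker \cite{Al1,Al2}. For $F\in\mathcal F_a$ the functions $\Delta_\Lambda F$, $\nabla F$ and $H^a_{Z'}F$ are bounded.

\begin{lemma}\label{l:cone}
The operator $-L_a$ is invertible on polynomials, and its inverse extends to a positive bounded operator $R_a$ on $C(\overline\B)$. If $F\in\mathcal F_\gamma$, then $F^p\in\mathcal F_{\gamma+1}$ and $R_\gamma(F^p)\in\mathcal F_\gamma$. Furthermore, for $H^a=H^a_{Z'}$ and for $H^a=\Delta_\Lambda$,
\begin{equation}\label{e:power}
H^{\gamma+1}(F^p)\le p\,(1+4/k)\,F^{p-1}H^\gamma F .
\end{equation}
\end{lemma}

\begin{proof}
At a point where a polynomial $f$ attains its minimum over $\overline\B$ we have $-L_af\le2ac_af$. On $S$ this follows from \eqref{e:bdry}, since $k\le2c_a$. Thus $2ac_a\min f\ge\min(-L_af)$. So $L_a$ is injective, hence bijective, on the polynomials of bounded degree, and the first claim follows.

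A direct computation gives $M^{\gamma+1}_\Lambda(F^p)=pF^{p-1}M_\Lambda^\gamma F$. When $(F,\gamma)$ is replaced by $(F^p,\gamma+1)$, the last term of \eqref{e:square} is multiplied by $p(1+4/k)F^{p-1}$, and so is $\Delta_\Lambda F-M^\gamma_\Lambda F$. This proves \eqref{e:power} and $F^p\in\mathcal F_{\gamma+1}$.

For $r<1$ the function $f_r(Z)=F^p(rZ)$ is $(\gamma+1)$-admissible and smooth on $\overline\B$. Approximate it by polynomials in $C^2$. Lemma \ref{l:ops} iii) gives
\[
H^\gamma R_\gamma f_r=R_{\gamma+1}H^{\gamma+1}f_r\ge0
\]
in the sense of distributions, as well as a bound for $\Delta R_\gamma f_r$ independent of $r$. Now let $r\to1$. Interior smoothness follows from ellipticity.
\end{proof}

In the rest of this section $u$ is a solution on $\G$ minus at most one point. By Lemma \ref{l:weak}, $v\in L^p(S)$ solves \eqref{e:YS} on all of $S$ in the sense of distributions, so $v=\mathcal K(v^p)|_S$. Also $\int_Sv^p=\int_Sv$, and hence $\int_Sv\le1$. For $\lambda>1$ define
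\[
F_0^\lambda(Z)=c_0\int_S|\Pi_{\Lambda_\zeta}Z-\lambda\zeta|^{-2\gamma}v(\zeta)^p\,d\zeta,\qquad F^\lambda_{j+1}=k\gamma R_\gamma\big((F_j^\lambda)^p\big).
\]
These functions lie in $\mathcal F_\gamma$ by Lemmas \ref{l:ops} and \ref{l:cone}. As $\lambda\downarrow1$ they increase to limits $F_j$.

\begin{prop}\label{p:ext}
The functions $F_j$ increase to a $\gamma$-admissible solution $F$ of $-L_\gamma F=k\gamma F^p$ in $\B$. It has boundary values $v$ wherever $v$ is smooth. The function $Y=\delta F^{1/\gamma}$ satisfies
\begin{equation}\label{e:grad}
\D Y^\gamma=\tfrac14k\gamma Y^{\gamma+1},\qquad \mathfrak e:=1-Y-\|d\log Y\|^2\ge0 .
\end{equation}
\end{prop}

\begin{proof}
By monotone convergence $F_0=\mathcal K(v^p)$, and $F_j=v$ on $S$ for every $j$. Being positive, $R_\gamma$ is given by a kernel of measures, and $F_{j+1}=k\gamma R_\gamma(F_j^p)$. For continuous $f\ge0$ the function $k\gamma R_\gamma f-\mathcal K(f|_S)$ vanishes on $S$ and is a supersolution of $L_\gamma$, so it is non-negative. Hence $F_1\ge F_0$, and by induction $F_{j+1}\ge F_j$.

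Each $F_j^\lambda$ is subharmonic, so it is bounded by the Euclidean Poisson integral of $v$. Thus $F$ lies between $\mathcal K(v^p)$ and this Poisson integral. This gives local boundedness and the boundary values. The equation and the linear inequalities $H^\gamma_{Z'}F\geq0$ pass to the limit, and $F$ is smooth.

The first formula in \eqref{e:grad} follows from \eqref{e:D}. For the second, write $\Lambda_Z^\perp$ as an orthogonal sum of lines $\Lambda_i$. The principal part of $L_\gamma$ is $\delta\Delta_{\Lambda_Z}+\sum\Delta_{\Lambda_i}$. Admissibility then gives
\[
\Gamma(\log F)-4\gamma Z\cdot\nabla\log F\le4\gamma^2(1-F^{1/\gamma}).
\]
The left side equals $4\gamma^2\delta^{-1}(\|d\log Y\|^2-|Z|^2)$, so $\mathfrak e\ge0$.
\end{proof}

In particular $Y\le1$. The points where $Y$ is close to $1$ detect bubbles.

\begin{lemma}\label{l:top}
Suppose that $Y(z_i)\to1$, where $z_i=(\xi_i,s_i)\in\G\times(0,\infty)$. Let $u_i(\xi)=s_i^\gamma u(\xi_iD_{\sqrt{s_i}}\xi)$. Then $u_i\ge(1-o(1))B$, and $v_i=u_i/B\to1$ in $L^1(S)$.
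\end{lemma}

\begin{proof}
Move $z_i$ to the center of $\B$ by the same translation and dilation. The transformed function $Y_i$ satisfies \eqref{e:grad}, and $(Y_i/\delta)^\gamma$ has boundary values $v_i$. Write $Y_i=\cosh^{-2}(r_i/2)$ with $r_i\geq0$. By \eqref{e:grad}, $r_i$ is $1$-Lipschitz for the hyperbolic metric. Also $\delta=\cosh^{-2}(d/2)$, where $d$ is the distance from $0$. Hence $Y_i\ge e^{-r_i(0)}\delta$, and $v_i\ge e^{-\gamma r_i(0)}\to1$. Since $\int_Sv_i\le1$, the lemma follows.
\end{proof}

Now let $H$ be either $H_P^\gamma$ or $\Delta_x$; the latter is a sum of operators $\Delta_\Lambda$. Put $N_j^\lambda=\delta^{\gamma+1}HF_j^\lambda\ge0$.

\begin{prop}\label{p:vanish}
Assume that $u$ is bounded if $H=H^\gamma_P$, and that $|x|^2u^{p-1}$ is bounded if $H=\Delta_x$. Assume also that $\sup_{j\ge2,\,\lambda>1}N_j^\lambda(z_i)\to0$ for every sequence with $Y(z_i)\to1$. Then $HF\equiv0$.
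\end{prop}

\begin{proof}
We first show that $N_0^\lambda\le CY^\gamma$ uniformly in $\lambda$. Apply Lemma \ref{l:ops} i) to
\[
\kappa^\lambda=|\Pi_{\Lambda_\zeta}Z-\lambda\zeta|^2\ge\max\{\kappa(Z,\zeta),(\lambda-1)^2\}.
\]
For $\Delta_x$ the factor $\ell$ is the value of $|x|^2B^{p-1}$ at $\zeta$. For $H^\gamma_P$ it is at most $2\kappa(P,\zeta)+2(\lambda-1)^2$, and $\kappa(P,\zeta)=4B^{p-1}$. In both cases
\[
HF_0^\lambda\le C\int_S\kappa(Z,\cdot)^{-\gamma-1}v+CF_0 .
\]
By \eqref{e:Poisson} and \eqref{e:YS} the integral is a multiple of $F_0/\delta$. This gives the bound.

By \eqref{e:D}, Lemma \ref{l:ops} iii) and \eqref{e:power},
\begin{equation}\label{e:iter}
\D N^\lambda_{j+1}\le\mathcal VN_j^\lambda,\qquad\mathcal V=\tfrac14(\gamma+1)(k+4)Y .
\end{equation}
We shall use the following comparison principle. Suppose $N=O(\delta^{\gamma+1})$, $\Psi\ge0$, $\D N\le\D\Psi$ in an open set $\Omega$, and $N\le\Psi$ on $\B\cap\partial\Omega$. Then $N\le\Psi$ in $\Omega$. Indeed, $\D\delta^\gamma>0$, so $(N-\Psi)/\delta^\gamma$ has no positive maximum.

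From \eqref{e:grad} we find, for every real $\nu$,
\begin{equation}\label{e:powers}
\frac{(\D-\mathcal V)Y^{\gamma+1+\nu}}{Y^{\gamma+1+\nu}}=(\gamma+1+\nu)(1+\nu)\,\mathfrak e-\nu(1+\nu)+\nu\Big(\nu+\gamma+2+\frac k4\Big)Y .
\end{equation}
In particular $\D Y^{\gamma+1}\ge\mathcal VY^{\gamma+1}$ and $\D Y^{\gamma+1/2}\ge\frac14Y^{\gamma+1/2}$. Comparison gives $N_1^\lambda,N_2^\lambda\le CY^{\gamma+1/2}$.

Fix $\varepsilon>0$. By hypothesis there is $Y_1<1$ with $N_j^\lambda\le\varepsilon Y^{\gamma+1}$ on $\{Y\ge Y_1\}$ for all $j\ge2$ and all $\lambda$. On $\{Y\le Y_1\}$ let
\[
\Phi=Y^{\gamma+1}\big(Y^{-1/2}-C_1Y^\nu+C_2\big).
\]
First take $\nu$ so large that the last two terms of \eqref{e:powers} add up to at most $-1$ for $Y\le Y_1$. Then take $C_1$ large, and finally $C_2\ge C_1(\gamma+1+\nu)(1+\nu)$. By \eqref{e:powers}, $(\D-\mathcal V)\Phi\ge\frac18Y^{\gamma+1/2}$, and $\Phi$ is comparable to $Y^{\gamma+1/2}$. Hence $\mathcal V\Phi\le\vartheta\,\D\Phi$ for some $\vartheta<1$. Induction based on \eqref{e:iter} and comparison yields
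\[
N_j^\lambda\le\varepsilon Y^{\gamma+1}+C\vartheta^{j}\Phi\quad\text{on }\{Y\le Y_1\},\qquad j\ge2 .
\]
Let $\lambda\to1$, then $j\to\infty$, and then $\varepsilon\to0$.
\end{proof}

\section{Growth estimates and symmetry}\label{s:sym}

For $v\ge0$ let $\varrho(v)=v^p-1-p(v-1)$. This is non-negative and vanishes only at $v=1$.

\begin{lemma}\label{l:iso}
Let $v_i=u_i/B\ge0$ in $L^p(S)$ satisfy $\A v_i=k\gamma(v_i^p+e_i)$. Suppose that the $e_i$ are bounded in $L^1(S)$ with supports shrinking to $P$, and that $u_i\to B$ locally uniformly on $\G$. Then, after rescalings which tend to the identity,
\[
\int_S\big(\varrho(v_i)+e_i\big)=o\Big(\int_S\big(\varrho(v_i)+|e_i|\big)\Big).
\]
\end{lemma}

\begin{proof}
Integrating the equation bounds $v_i$ in $L^p$, so $v_i\to1$ in $L^1$. Consider $\int_{\G}\tilde B^pu_i$ as a function of the bubble $\tilde B$. It converges locally uniformly to $\int\tilde B^pB$, which by H\"older's inequality has a strict maximum at $\tilde B=B$. After small rescalings we may therefore assume that $B$ is a critical point. The $k+m+1$ derivatives of $\tilde B/B$ at $B$ are independent and lie in the kernel of $\A-pk\gamma$. So they span the linear functions, and $v_i-1$ is orthogonal to that kernel.

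Put $E_i=\varrho(v_i)+e_i$. Then $(\A-pk\gamma)(v_i-1)=k\gamma E_i$, and the Fredholm alternative in $L^1$ gives $\|v_i-1\|_1\le C\|E_i\|_1$. Outside any neighborhood of $P$ we have $E_i=o(|v_i-1|)$ uniformly, so the mass of $|E_i|$ there is $o(\|E_i\|_1)$. Since $E_i$ is orthogonal to the linear functions,
\[
\int_SE_i=\int_SE_i\,(1-\zeta\cdot P)=o(\|E_i\|_1).\qedhere
\]
\end{proof}

\begin{prop}\label{p:bounded}
A bounded entire solution is a bubble.
\end{prop}

\begin{proof}
Suppose first that $Y(\xi_i,s_i)\to1$ along a sequence with $s_i$ bounded. The rescalings $u_i$ of Lemma \ref{l:top} are then uniformly bounded, so they converge to $B$ locally uniformly. Lemma \ref{l:iso} with $e_i=0$ gives $\varrho(v_i)\equiv0$ for large $i$. Thus $u$ is a bubble.

Otherwise $Y(z_i)\to1$ forces $s_i\to\infty$. Take $H=H_P^\gamma$ and $U_j=\delta^\gamma F_j^\lambda$. We have $0<U_j\le1$ and $\D U_{j+1}=\frac14k\gamma U_j^p$. Hence the $U_j$, $j\ge2$, are uniformly bounded in $C^2$ on hyperbolic unit balls. By \eqref{e:Cayley},
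\[
N_j^\lambda=4s^{-1}\cdot s^{\gamma+2}\Delta_w(s^{-\gamma}U_j).
\]
The operator $s^{\gamma+2}\Delta_ws^{-\gamma}$ commutes with translations and dilations, so $N_j^\lambda\le C/s$. Proposition \ref{p:vanish} gives $H_P^\gamma F=0$. By \eqref{e:square} we get $|\nabla F(0)|\ge2\gamma F(0)$, that is, $\|d\log Y\|\ge1$ at $0$. This contradicts \eqref{e:grad}.
\end{proof}

\begin{prop}\label{p:bounds}
Let $u$ be a solution in a punctured neighborhood of $o$. Either the singularity is removable, or $C^{-1}\le\rho^{2\gamma}u\le C$ near $o$.
\end{prop}

\begin{proof}
\emph{The upper bound.} Let $\tilde u=\chi u$, where $\chi$ is a cut-off equal to $1$ near $o$. Then $-\triangle_{\G}\tilde u=k\gamma(\tilde u^p+\tilde e)$ on $\G$, with $\tilde e$ bounded and compactly supported away from $o$.

Suppose $\rho^{2\gamma}u$ is unbounded near $o$. By the doubling lemma \cite[Lemma 5.1]{PQS}, rescalings of $\tilde u$ about points $\xi_i\to o$, at scales $\lambda_i\to0$, converge locally uniformly to a bounded entire solution. By Proposition \ref{p:bounded} we may take this solution to be $B$, and apply Lemma \ref{l:iso}.

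In the original coordinates $v_i=\tilde u/B_i$, where the bubbles $B_i$ satisfy $\lambda_i^{-2\gamma}B_i\to|w|^{-2\gamma}$ away from $o$. Up to a fixed factor,
\[
\int_Se_i=\int_{\G}B_i\tilde e,\qquad\int_S|e_i|=O(\lambda_i^{2\gamma}),\qquad\int_S\varrho(v_i)=\int_{\G}B_i^{p+1}\varrho(\tilde u/B_i).
\]
Divide the conclusion of Lemma \ref{l:iso} by $\lambda_i^{2\gamma}$. Fatou's lemma gives $\int|w|^{-2\gamma}(\tilde u^p+\tilde e)\le0$. On the other hand, integration by parts gives
\[
\int_{\G}|\varepsilon+w|^{-2\gamma}(\tilde u^p+\tilde e)=\int_{\G}\varepsilon|\varepsilon+w|^{-2\gamma-2}\,\tilde u .
\]
As $\varepsilon\downarrow0$ the left side tends to the previous integral. The right side stays above a positive constant, because $\liminf_ou>0$. This is a contradiction.

\emph{The lower bound.} We argue as in \cite{KMPS}. The upper bound gives a uniform Harnack inequality on dyadic annuli. Let $m(r)$ be the mean of $u_r$ over $\{\rho=1\}$, and suppose $\liminf_{r\to0}m(r)=0$.

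If $\limsup_{r\to0} m>0$, then $m$ has local minima $r_i\to0$ with $m(r_i)\to0$. A subsequence of $u_{r_i}/m(r_i)$ converges smoothly on $\G\setminus\{o\}$ to $b_1|w|^{-2\gamma}+b_2$. Since $m'(r_i)=0$, we have $b_1=b_2=\frac12$. Then $\Po(u)/m(r_i)^2$ tends to a non-zero multiple of $b_1b_2$; see \eqref{e:Ham} below. This is impossible, since $\Po(u)$ is fixed and $m(r_i)\to0$.

Hence $u^{p-1}=o(\rho^{-2})$. For any $\varepsilon>0$ we then have $u\le C+\varepsilon\,(\rho^{-2}u1_\Omega)*\rho^{-4\gamma}$ in a small ball $\Omega$. For $0<b<4\gamma$ one has $\rho^{-b-2}*\rho^{-4\gamma}\le C_b\rho^{-b}$. Iterating with $b=1$ and $b=2\gamma$ gives $u\le C\rho^{-1}$. Since $p<2$, the potential of $u^p$ is bounded. So $u$ is bounded and the singularity is removable.
\end{proof}

We call a solution on $\G\setminus\{o\}$ \emph{singular} if it is not a bubble.

\begin{thrm}\label{t:sym}
A singular solution satisfies $C^{-1}\le\rho^{2\gamma}u\le C$ on $\G\setminus\{o\}$ and depends only on $w_0=|x|^2/4$ and $|t|$. On the half-space $\{w_0>0\}$ the function $Y=4w_0u^{1/\gamma}$ satisfies
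\begin{equation}\label{e:grad2}
w_0^2|\nabla_w\log Y|^2\le1-Y .
\end{equation}
It is non-increasing in $|t|$ on each hemisphere $|w|=\mathrm{const}$.
\end{thrm}

\begin{proof}
Apply Proposition \ref{p:bounds} at $o$ and, after the Kelvin transform, at infinity. If one of the two singularities were removable, then $u$ or its Kelvin transform would be a bounded entire solution, hence a bubble. This gives the two-sided bound.

Next, the extension has $\sup Y<1$. Otherwise take the rescalings $u_i$ of Lemma \ref{l:top}. They are uniformly comparable to the power $-2\gamma$ of the distance from their singular points. These points stay bounded, because $u_i\ge B/2$. So $u_i\ge C^{-1}(1+\rho)^{-2\gamma}$, which is incompatible with $u_i\to B$ in $L^1_{loc}$.

Proposition \ref{p:vanish} now gives $\Delta_xF=0$, and admissibility gives $\nabla_xF=0$. The second component of $\mathcal C$ depends only on $w$. Hence $u$ and its extension to the Siegel domain are one and the same function of $w$. Restricting \eqref{e:grad} to $x=0$ gives \eqref{e:grad2}.

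The equation has become $w_0\Delta_wu+\frac k2\partial_{w_0}u+k\gamma u^p=0$. It is invariant under the isometries of the real hyperbolic space $\{w_0>0\}$, with $Y$ transforming as a scalar. We claim that on a hyperbolic half-space $\Sigma$ whose closure contains neither $0$ nor $\infty$, the function $Y$ is at most its reflection in $\partial\Sigma$.

After an isometry $\Sigma=\{t_1>0\}$, both singular points lie in $\{t_1<0\}$, and $u$ is regular at infinity. We move planes in integral form, as in \cite{T}. For $b\ge0$ let $u^b$ be the reflection of $u$ in $t_1=b$, and let $\psi=(u-u^b)_+1_{\{t_1>b\}}$. This vanishes near the singular points of $u^b$. Testing the equations with $\psi$ and using the Folland--Stein inequality, we get
\[
\int_{\G}\sum_i(X_i\psi)^2\le C\Big(\int_{\{\psi>0\}}u^{p+1}\Big)^{2/Q}\int_{\G}\sum_i(X_i\psi)^2 .
\]
Thus $\psi=0$ for large $b$. Whenever $\psi=0$, the strong maximum principle gives $u<u^b$ for $t_1>b$, $w_0>0$, since $u^b$ is singular in this region and $u$ is not. By dominated convergence and the displayed inequality, $\psi=0$ for nearby $b$ as well. So $\psi=0$ down to $b=0$, which proves the claim.

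Apply the claim to the hyperplanes perpendicular to a geodesic which leaves the axis $\{t=0\}$ at a right angle. This gives the monotonicity. Letting these hyperplanes tend to the axis gives symmetry under all linear reflections in $t$.
\end{proof}

\section{A monotonicity formula}\label{s:mono}

Put $\sigma=\log|w|$ and $c=w_0/|w|\in[0,1]$. Write a singular solution as $u=|w|^{-\gamma}W(\sigma,c)$, and call $W$ a \emph{profile}. By Whitney's theorem on even functions $W$ is smooth on $\R\times[0,1]$. By interior estimates all its derivatives are bounded. The equation reads
\begin{equation}\label{e:W}
W_{\sigma\sigma}=A_0W-\frac{k\gamma}cW^p,\qquad A_0=\gamma^2-(1-c^2)\partial_c^2-\Big(\frac k{2c}-(2\gamma+1)c\Big)\partial_c .
\end{equation}
Let $\la\cdot,\cdot\ra$ and $\|\cdot\|$ now refer to the measure $d\mu=c^{k/2}(1-c^2)^{m/2-1}dc$. The operator $A_0$ is symmetric, and expressions $\la A_0\phi,\psi\ra$ are understood as forms. Its eigenfunctions are Jacobi polynomials in $c^2$, and its first two eigenvalues are $\gamma^2$ and $\gamma^2+4\gamma+4$. Substitution shows that $\Po(u)$ is a fixed positive multiple of
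\begin{equation}\label{e:Ham}
\mathcal H(W)=\tfrac12\|W_\sigma\|^2-\tfrac12\la A_0W,W\ra+\tfrac{k\gamma}{p+1}\la W^p/c,W\ra .
\end{equation}

\subsection{Pointwise bounds}

\begin{lemma}\label{l:profile}
For a profile $W$ let $q(\sigma)=4W(\sigma,1)^{1/\gamma}$. Then
\begin{gather}
0<q\le1,\qquad|q'|\le q\sqrt{1-q},\label{e:q}\\
W(\sigma,1)\le W(\sigma,c)\le\Big(\frac2{1+c}\Big)^\gamma W(\sigma,1).\label{e:pinch}
\end{gather}
\end{lemma}

\begin{proof}
Formula \eqref{e:q} is \eqref{e:grad2} on the axis $c=1$. Let $f=W^{-1/\gamma}$, so that $Y=4c/f$, and let $|\nabla f|^2=f_\sigma^2+(1-c^2)f_c^2$. Equation \eqref{e:W} becomes
\[
f_{\sigma\sigma}+(\gamma^2-A_0)f-(\gamma+1)|\nabla f|^2/f+\gamma f-k/c=0 .
\]
In particular $\xi=f_c-2$ vanishes at $c=0$. Theorem \ref{t:sym} says that $cf_c\le f$ and
\[
\mathfrak m:=1-\frac{|\nabla f|^2}{f^2}-\frac{2cf_c}f+\frac{2\xi}{cf}\ge0 .
\]
Differentiating the equation in $c$ gives
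\begin{equation}\label{e:xi}
\mathcal T\xi=\frac{k\xi}{2c^2}+(\gamma+1)f_c\Big(\mathfrak m-\frac{2\xi}{cf}\Big),
\end{equation}
where
\[
\mathcal T=\partial_\sigma^2+(1-c^2)\partial_c^2+\Big(\frac k{2c}-(2\gamma+3)c\Big)\partial_c-\frac{2(\gamma+1)}f\big(f_\sigma\partial_\sigma+(1-c^2)f_c\partial_c\big).
\]
The drift of $\mathcal T$ points inwards at $c=1$. Passing to a limit of $\sigma$-translates, we may assume that the extrema below are attained.

At a negative minimum of $f_c$ we have $c>0$ and $\mathcal T\xi\ge0$, while the right side of \eqref{e:xi} is negative. Thus $f_c\ge0$.

Next let $\hat\xi=\xi/c$ and $\hat{\mathcal T}=c\mathcal T+2(1-c^2)\partial_c$. This operator has smooth coefficients and an inward drift at both ends, and $\hat{\mathcal T}c\ge k/2+2-Cc$. From \eqref{e:xi},
\[
\hat{\mathcal T}\hat\xi=c\hat\xi\,\big(2\gamma+3-2(\gamma+1)cf_c/f\big)+(\gamma+1)f_c\mathfrak m .
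\]
This is at least $c\hat\xi$ where $\hat\xi>0$. If $\sup\hat\xi>0$, then for small $\varepsilon$ we would have $\hat{\mathcal T}(\hat\xi+\varepsilon c)>0$ at a maximum of $\hat\xi+\varepsilon c$, which is absurd.

So $0\le f_c\le2$. Since $f(\sigma,1)=4/q\ge4$, we obtain $\frac12(1+c)f(\sigma,1)\le f\le f(\sigma,1)$. This is \eqref{e:pinch}.
\end{proof}

Consider the linear equation
\begin{equation}\label{e:lin}
\phi_{\sigma\sigma}=(A_0-V)\phi,\qquad qV_-\le V\le qV_+,\qquad V_-=\frac{k(\gamma+1)}{4c},\quad V_+=\frac{k(\gamma+1)}{2c(1+c)},
\end{equation}
where $q(\sigma)$ satisfies \eqref{e:q}. By Lemma \ref{l:profile} the linearization of \eqref{e:W} at a profile has this form. We call its solutions \emph{Jacobi fields}.

The difference of two profiles also satisfies an equation \eqref{e:lin}. Indeed, \eqref{e:pinch} is linear in $W$. In terms of $U=q^\gamma$, the second inequality in \eqref{e:q} reads $|U'|\le\gamma\sqrt{U(U-U^p)}$, and the right side is concave. So both conditions hold on the segment joining the two profiles. We then average $V$ and $q$ over this segment, using that $q\sqrt{1-q}$ is concave.

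\subsection{Spectral inequalities}
Let $K=(k+4m)/8$ and $\theta_1=K+\frac14$.

\begin{lemma}\label{l:spec}
There are a positive smooth function $e(c)$ with $\|e\|=1$ and a number $\theta_0\ge4K$ such that, for all $\phi$,
\begin{gather}
\la(A_0-V_+-\theta_1)\phi,\phi\ra+4K\la\phi,e\ra^2\ge0,\label{e:s1}\\
\la(A_0-\theta_0)\phi,\phi\ra+12K\la\phi,e\ra^2\ge0,\label{e:s2}\\
\la A_0e,e\ra\le\theta_0,\qquad\la(A_0-V_-)e,e\ra\le\theta_1 .\label{e:s3}
\end{gather}
\end{lemma}

\begin{proof}
We use the variable $z=(1-c)/(1+c)$. Let $\E$ denote the mean for the Beta distribution $z^{m/2-1}(1-z)^{k/2-1}dz$, and let $\omega=(1-z)/(1+z)^2$. We take $e$ proportional to $(1+z)^a$, where now $a=\gamma-\frac12+l$, with $l=2$ if $m=3$ and $l=1$ if $m=7$. Put $g=(1+z)^l$. For any real $b$,
\begin{equation}\label{e:A0}
\frac{A_0(1+z)^b}{(1+z)^b}=(\gamma-b)^2+\frac{bk}{2c(1+c)}-\frac{b(2b+1-2\gamma)}{1+c}.
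\end{equation}

\emph{Proof of \eqref{e:s1}.} Write $\phi=(1+z)^{\gamma-1/2}\chi$. Normalizing $\mu$ suitably and using \eqref{e:A0}, we have $\|\phi\|^2=\E[\omega\chi^2]$, $\la\phi,e\ra^2=\E[\omega g\chi]^2/\E[\omega g^2]$, and
\[
\la(A_0-V_+)\phi,\phi\ra=\E\big[z(1-z)\chi_z^2+(\tfrac14\omega-\tfrac38k)\chi^2\big].
\]
The Jacobi operator of $\E$ has spectral gap $(k+m)/2=K+3k/8$. Hence
\[
\la(A_0-V_+-\theta_1)\phi,\phi\ra\ge K\,\E[(1-\omega)\chi^2]-\tfrac12(k+m)\,\E[\chi]^2 .
\]
Splitting $1=b\omega g+(1-b\omega g)$, the Cauchy--Schwarz inequality gives
\[
\E[\chi]^2\le I\,\big(4\la\phi,e\ra^2+\E[(1-\omega)\chi^2]\big),\qquad I=\frac{b^2}4\E[\omega g^2]+\E\Big[\frac{(1-b\omega g)^2}{1-\omega}\Big].
\]
So it suffices to find $b$ with $4(k+m)I\le k+4m$. Note that $1-\omega=z(3+z)/(1+z)^2$.

For $m=3$ take $b=1$ and use $(1+z)^2/(3+z)\le(1+2z)/3$. Then $4I\le\E[1+\frac73z+\frac53z^2-z^3]$, and
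\[
4(k+3)I\le k+10+\frac{25k+70}{(k+5)(k+7)}\le k+12 .
\]
For $(k,m)=(8,7)$ take $b=7/5$ and use $1/(3+z)\le(4-z)/12$. Here $\E[1/z]=\frac{13}5$, $\E[z]=\frac7{15}$ and $\E[z^2]=\frac{21}{85}$. Thus
\[
I\le\frac{98}{375}+\frac1{75}\E\Big[\frac4z-49+156z-36z^2\Big]=\frac{3817}{6375}<\frac35,
\]
as required.

\emph{Proof of \eqref{e:s3}.} Let $y=\la ze,e\ra$. Since $(1-c^2)e_c^2=a^2ze^2$, we have $\la A_0e,e\ra=\gamma^2+a^2y$. Comparing with \eqref{e:A0} gives
\[
\la V_-e,e\ra=(\gamma+1)\big(\gamma+ay+\tfrac14(2-m)(1+y)\big).
\]
For $m=3$ we take $\theta_0=\gamma^2+\frac53(\gamma+1)$. This is at least $4K=2\gamma+4$, as $\gamma\ge2$. With $N=k+5\ge9$ we have $a=(N+5)/4$, $4\gamma+4=N+3$, and
\[
y=\frac{3(N^2+16N+83)}{(N+4)(N^2+8N+27)}.
\]
The first inequality in \eqref{e:s3} is then $11N^4+66N^3-512N^2-5370N-12195\ge0$. It holds at $N=9$, and the left side divided by $N^3$ is increasing. For the second,
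\[
\la(A_0-V_-)e,e\ra=\tfrac14-\tfrac34\gamma+(1+\tfrac34\gamma)y\le\tfrac54<\theta_1 .
\]
For $m=7$ we have $\gamma=5$, $K=\frac92$, $a=\frac{11}2$ and $y=\frac7{17}$. We take $\theta_0=\frac{75}2$. Then $\la A_0e,e\ra=25+\frac{847}{68}<\theta_0$ and $\la V_-e,e\ra=33$, which gives both inequalities.

\emph{Proof of \eqref{e:s2}.} Put $\epsilon=\theta_0-\gamma^2$, $d=4\gamma+4$ and $\pi_0=\la e,1\ra^2/\|1\|^2$. Split $\phi=\phi_0+\phi_\perp$, with $\phi_0$ constant and $\phi_\perp$ orthogonal to the constants. The left side of \eqref{e:s2} is at least $(d-\epsilon)\|\phi_\perp\|^2+12K\la\phi,e\ra^2-\epsilon\|\phi_0\|^2$. Also $\sqrt{\pi_0}\,\|\phi_0\|\le|\la\phi,e\ra|+\sqrt{1-\pi_0}\,\|\phi_\perp\|$. By Cauchy--Schwarz it suffices to show
\begin{equation}\label{e:pi}
\frac{\pi_0}\epsilon-\frac{1-\pi_0}{d-\epsilon}\ge\frac1{12K}.
\end{equation}
For $m=3$ we have $\epsilon=\frac5{12}d$, and \eqref{e:s3} gives $\pi_0\ge1-\epsilon/d=\frac7{12}$. So the left side is at least $\frac{24}{35(k+8)}$, which exceeds $\frac2{3(k+12)}=\frac1{12K}$.

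For $m=7$ the measure $e^2d\mu$ is the Beta distribution with parameters $(\frac72,5)$. Writing $\E'$ for its mean, $\pi_0=\E'[(1+z)^{-11/2}]^2/\E'[(1+z)^{-11}]$. Returning to the variable $c$, the denominator is $2^{-7}\mathrm B(\frac52,\frac72)/\mathrm B(\frac72,5)<0.0507$. The function $(1+z)^{-11/2}$ lies above its cubic Taylor polynomial at the mean $z=\frac7{17}$. The second and third central moments are $\frac{140}{5491}$ and $\frac{80}{93347}$. This gives $\E'[(1+z)^{-11/2}]>0.182$, so $\pi_0>0.65$. Now \eqref{e:pi} follows from $\frac{0.65}{12.5}-\frac{0.35}{11.5}>\frac1{54}$.
\end{proof}

\subsection{The formula}
We can now prove the main technical result. Given $q$ as in \eqref{e:q}, let $\theta=(1-q)\theta_0+q\theta_1$. This function lies between two positive constants. Let $y_+$ and $y_-$ be the increasing and the decreasing positive solution of $y''=\theta y$ on $\R$, with $y_\pm(0)=1$. Put
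\[
\lambda_\pm=\pm y_\pm'/y_\pm,\qquad h=2/(\lambda_++\lambda_-),\qquad M=A_0-V-\theta .
\]

\begin{thrm}\label{t:mono}
Let $\phi$ be a smooth solution of \eqref{e:lin}. Write $\phi/y_+=\alpha e+b$ with $\la b,e\ra=0$, and set
\[
\mathcal Q=\|b\|^2-\alpha^2+h\big(\la b,b'\ra-\alpha\alpha'\big)-\tfrac12h^2\alpha'^2,\qquad\chi=b-\tfrac12h\alpha'e,
\]
where primes denote derivatives in $\sigma$. Then
\begin{equation}\label{e:mono}
\frac{\mathcal Q'}h=\|b'\|^2+\la-Me,e\ra\big(\alpha+\tfrac12h\alpha'\big)^2+\Big[\la M\chi,\chi\ra+\frac4{h^2}\la\chi,e\ra^2\Big],
\end{equation}
and each of the three terms is non-negative. If $\|\phi\|+\|\phi'\|$ grows at most polynomially and $\la\phi,e\ra=\la\phi',e\ra=0$ at one point, then $\phi\equiv0$.
\end{thrm}

\begin{proof}
The function $\psi=\phi/y_+$ satisfies $\psi''+2\lambda_+\psi'=M\psi$. Also $h'=2\lambda_+h-2$, so that $(h\psi')'=hM\psi-2\psi'$. Therefore
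\[
\mathcal Q'/h=\|b'\|^2+\alpha'^2+\la M\psi,b-\alpha e\ra-h\alpha'\la M\psi,e\ra .
\]
Expanding with the symmetry of $M$ gives \eqref{e:mono}.

By \eqref{e:s3} and $V\ge qV_-$ we have $\la Me,e\ra\le0$. For the last term let $\lambda=\sqrt K(2-q)$. By \eqref{e:q},
\[
|\lambda'|+\lambda^2\le\sqrt Kq\sqrt{1-q}-Kq(1-q)+4K(1-q)+Kq\le\tfrac14q+4K(1-q)+Kq\le\theta .
\]
Since $\pm\lambda_\pm'+\lambda_\pm^2=\theta$, we get $\pm(\lambda-\lambda_\pm)'\le-(\lambda+\lambda_\pm)(\lambda-\lambda_\pm)$. All these functions are bounded on $\R$, so $\lambda_\pm\ge\lambda$. Hence
\[
4/h^2\ge4K(2-q)^2\ge4Kq+12K(1-q).
\]
On the other hand, $M\ge q(A_0-V_+-\theta_1)+(1-q)(A_0-\theta_0)$. By \eqref{e:s1} and \eqref{e:s2} the last term of \eqref{e:mono} is non-negative.

For the final claim we may assume that the point is $\sigma=0$. Since $y_+$ grows exponentially, $\mathcal Q\to0$ at $+\infty$. Hence
\[
\mathcal Q(0)=(1-h\lambda_+)\|\phi\|^2+h\la\phi,\phi'\ra\le0\qquad\text{at }\sigma=0.
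\]
Reversing $\sigma$ gives $(1-h\lambda_-)\|\phi\|^2-h\la\phi,\phi'\ra\le0$. The two expressions add up to zero, so both vanish. Thus $\mathcal Q\equiv0$ for $\sigma\ge0$. There $b'=0$, and so $b=0$ because $b\to0$. The same holds for $\sigma\le0$. So $\phi=\la\phi,e\ra e$, and $\la\phi,e\ra$ solves a scalar linear equation with zero Cauchy data.
\end{proof}

\section{Proofs of the main theorems}

For a profile $W$ let $a(\sigma)=\la W,e\ra$. By Lemma \ref{l:profile} all profiles are bounded by one constant, and $a$ is uniformly comparable to $W$. In particular, the profiles with $a\ge\varepsilon$ form a compact set in $C^\infty_{loc}$. Theorem \ref{t:mono} gives the following.
\begin{itemize}
\item[(U)] A profile is determined by $(a,a')$ at one point. A Jacobi field $\phi$ of polynomial growth is determined by $\la\phi,e\ra$ and $\la\phi',e\ra$ at one point.
\end{itemize}
Thus two of the plane curves $(a,a')$ are disjoint unless the profiles are translates, and $W$ is even about each zero of $a'$. If $W$ is not constant in $\sigma$, then (U) applied to $W_\sigma$ shows that the zeros of $a'$ are simple.

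\subsection{Proof of Theorem \ref{t:global}}
\emph{Step 1. There is exactly one stationary profile $W_*$.} The space $H^1(\mu)$ embeds compactly in $L^{p+1}(\mu/c)$. Indeed, $p+1$ is below the critical exponents $2k/(k-2)$ at $c=0$ and $2m/(m-2)$ at $c=1$. A non-negative minimizer of the corresponding quotient gives, after scaling, a stationary profile.

If $V\le V_+$, then by \eqref{e:s1} the second eigenvalue of $A_0-V$ is positive. The difference of two distinct stationary profiles would therefore be a first eigenfunction, and so of one sign. This contradicts the identity $\la W_1^p/c,W_2\ra=\la W_2^p/c,W_1\ra$. Testing \eqref{e:W} with $W_*$ shows that $\mathcal H(W_*)<0$, and that the first eigenvalue $-\omega_0^2$ of the linearization at $W_*$ is negative.

\emph{Step 2. Every other profile is periodic.} Let $\mathcal X$ be the space of even $2\pi$-periodic functions of class $H^1(d\sigma\,d\mu)$. Even periodic profiles are the functions $\tilde W(\omega\sigma,c)$, where $\tilde W\in\mathcal X\setminus\{0\}$ solves
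\[
\Psi(\tilde W,\omega):=\tilde W-(A_0-\omega^2\partial_\sigma^2)^{-1}(k\gamma\tilde W_+^p/c)=0 .
\]
Here we use that such weak solutions lift to weak solutions of locally finite energy on $\G\setminus\{o\}$, which are smooth and positive. Weak Jacobi fields are smooth for the same reason. By the Folland--Stein inequality $\Psi$ is of class $C^1$, and it is smooth in $\omega$. At a profile its derivative in $\tilde W$ is the identity minus a compact operator.

At $(W_*,\omega_0)$ the kernel is spanned by $\phi_1(c)\cos\sigma$ with $\phi_1>0$, and the eigenvalue crosses zero transversally. The Crandall--Rabinowitz theorem \cite{CR} gives periodic profiles converging to $W_*$ for which $a-a_*$ changes sign, where $a_*=\la W_*,e\ra$. Their curves surround the point $(a_*,0)$ and shrink to it. By disjointness, no non-stationary curve converges to $(a_*,0)$.

Now let $W$ be a non-stationary profile, and suppose $a'\ne0$ for all large $\sigma$. Then every limit of forward translates has constant $a$. By (U) and Step 1 it is $W_*$, which we have just excluded. So $a'$ has infinitely many zeros. Reflection at two consecutive zeros shows that $W$ is periodic, with one minimum and one maximum of $a$ in each period.

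\emph{Step 3. The periodic profiles form one curve.} Let $I$ be the set of values $\varepsilon=\min a$ of non-stationary profiles. For $\varepsilon\in I$ let $W^\varepsilon$ be the unique profile with $a(0)=\varepsilon$ and $a'(0)=0$.

At $W=W^\varepsilon$ the derivative of $(\tilde W,\omega)\mapsto(\Psi,a(0))$ is Fredholm of index zero. An element of its kernel gives an even Jacobi field $\phi+\vartheta\sigma W_\sigma$, with $\phi$ periodic and $\vartheta$ constant, whose two data at $0$ vanish. By (U) this field is zero, so $\vartheta=0$ and $\phi=0$. By the inverse function theorem $I$ is open, and $W^\varepsilon$ and its period are $C^1$ in $\varepsilon$.

By compactness $I$ is closed in $(0,\infty)\setminus\{a_*\}$. It is non-empty and bounded, and $a_*\notin I$ by (U). Hence $I=(0,a_*)$. As $\varepsilon\to a_*$ we have $W^\varepsilon\to W_*$. As $\varepsilon\to0$, Harnack's inequality gives $W^\varepsilon\to0$ in $C^\infty_{loc}$, so $\mathcal H(W^\varepsilon)\to0$.

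\emph{Step 4. The Hamiltonian is strictly monotone.} Write $\partial_\varepsilon W^\varepsilon=\phi+\vartheta\sigma W_\sigma$, with $\phi$ even and periodic. This Jacobi field is not zero. Differentiating \eqref{e:Ham},
\[
\frac{d\mathcal H}{d\varepsilon}=\la W_\sigma,\phi_\sigma\ra-\la W_{\sigma\sigma},\phi\ra+\vartheta\|W_\sigma\|^2 .
\]
This constant equals the mean of $\la2\phi_\sigma+\vartheta W_\sigma,W_\sigma\ra$ over a period. Suppose that it vanishes.

Let $\mathcal J=\partial_\sigma^2-A_0+V$ be the linearized operator. By (U), every odd Jacobi field of polynomial growth is a multiple of $W_\sigma$. The Fredholm alternative therefore gives an odd periodic $\phi_2$ with $\mathcal J\phi_2=-(2\phi_\sigma+\vartheta W_\sigma)$. Since $\mathcal J\phi=-2\vartheta W_{\sigma\sigma}$, the function
\[
\phi_2+\sigma\phi+\tfrac12\vartheta\sigma^2W_\sigma
\]
is an odd Jacobi field of polynomial growth. So it is a multiple of $W_\sigma$, and in particular bounded. This forces $\vartheta=0$ and $\phi=0$, a contradiction.

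Thus $\varepsilon\mapsto\mathcal H(W^\varepsilon)$ is a bijection from $(0,a_*)$ onto $(\mathcal H(W_*),0)$. Let $\Po_*$ be the invariant of $|w|^{-\gamma}W_*$. Together with Theorem \ref{t:sym} this proves b) and c), and shows that singular solutions have $\Po<0$. A solution which is smooth at $o$ has $\Po=0$, which gives a). \qed

\subsection{Proof of Theorem \ref{t:local}}
If the singularity is removable, then $\Po(u)=0$. Otherwise Proposition \ref{p:bounds} shows that the dilates $u_r$, $r\to0$, are precompact in $C^\infty_{loc}(\G\setminus\{o\})$, and that every limit is a singular solution. Every limit has the invariant $\Po=\Po(u)$. By Theorem \ref{t:global}, $\Po\in[\Po_*,0)$ and every limit is a dilate of $u^{\Po}$. This is the assertion. \qed

\subsection{Proof of Theorem \ref{t:sphere} and Corollary \ref{c:Hopf}}
The conformal qc automorphisms act transitively on pairs of distinct points of the sphere. The Cayley transform is qc conformal. If $\Theta$ is the standard form on $\G$, then $u^{4/(Q-2)}\Theta$ has constant positive qc-scalar curvature exactly when a constant multiple of $u$ solves \eqref{e:Y}; see \cite{IMV1}. So Theorem \ref{t:sphere} follows from Theorem \ref{t:global}.

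The stationary solution descends to $M$, so any constant qc-scalar curvature in the conformal class is positive. The lift of such a form is given by a solution which is invariant under $D_\lambda\circ R$, and hence is not a bubble. Fowler solutions are invariant under $R$, which gives the first claim.

Let $T$ be the period of a non-stationary profile. By \eqref{e:s1}, $A_0-V\ge-3K$. Wirtinger's inequality applied to $W_\sigma$ gives $(2\pi/T)^2\le3K=3(n+3)/2$. The profile descends to $M$ exactly when $2\log\lambda\in T\mathbb Z$, and the uniqueness statement follows.

Integrating \eqref{e:W} over a period shows that $\max a$ has a uniform positive lower bound. By Harnack's inequality, $T\to\infty$ as $\varepsilon\to0$. So $T$ takes all values above some $T_0$. Each integer $j\geq1$ with $2\log\lambda>jT_0$ then gives a different solution on $M$. \qed

\end{document}
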